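\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\M}{\mathcal{M}}
\newcommand*{\U}{\mathcal{U}}
\newcommand*{\X}{\mathcal{X}}
\newcommand*{\Y}{\mathcal{Y}}
\newcommand*{\E}{\mathrm{E}}
\newcommand*{\ty}{\mathfrak{t}}
\newcommand*{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\title{Orbitwise countings in affine invariant submanifolds}
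\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that in any affine invariant submanifold of a stratum of abelian
differentials, almost all primitive square-tiled surfaces with $n$ squares
lie in a bounded number of $\SL(2,\Z)$-orbits. These orbits are separated
by the periods modulo a fixed integer, and we give an asymptotic formula
for the size of each of them.
\end{abstract}

\maketitle

\footnotesize
\setcounter{tocdepth}{1}
\tableofcontents
\normalsize

\section{Introduction}

We extend the countings by orbit of Leli\`evre \& Royer \cite{LR}, in
asymptotic form, from the stratum $\mathcal H(2)$ to every
$\GL(2,\R)^+$-orbit closure.

Call a square-tiled surface \emph{primitive} if its absolute periods
generate $\Z+i\Z$. Let $\M$ be an orbit closure, that is, an affine
invariant submanifold of a stratum \cite{EM,EMM}. It can contain primitive
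surfaces with arbitrarily many squares only if it is arithmetic (defined by
rational equations in period coordinates) and of rank at least two. Once
an integer $N_0$ is chosen, the \emph{type} of a square-tiled surface of
$\M$ is the class of its period coordinates modulo $N_0$, up to the
monodromy of $\M$ and up to $\SL(2,\Z)$. There are finitely many types, and
the type is constant on each orbit.

\begin{thm}\label{thm:main}
Let $\M$ be an arithmetic affine invariant submanifold of complex dimension
$d$ and rank $r\geq2$. There exist an integer $N_0$ and, for each type
$\ty$, a constant $\kappa_\ty>0$ with the following property. Let
$\E_n^\ty$ be the set of primitive surfaces of $\M$ of type $\ty$ with $n$
squares. As $n$ tends to infinity among the integers for which $\E_n^\ty$
is not empty, this set contains an $\SL(2,\Z)$-orbit $O_n^\ty$ such that
\[
\#O_n^\ty\sim\#\E_n^\ty\sim
\kappa_\ty\,n^{d-1}\prod_{\ell\mid n}\Bigl(1-\frac1{\ell^{2r-2}}\Bigr).
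\]
\end{thm}

\begin{rem}
The letters $\ell$ and $p$ always denote primes. For $\mathcal H(2)$ one
has $d=4$ and $r=2$, and the two orbits for odd $n\geq5$ have sizes
$\frac3{16}(n-1)n^2\prod(1-\ell^{-2})$ and
$\frac3{16}(n-3)n^2\prod(1-\ell^{-2})$ by \cite{LR}. The convolution of
$n^{2r-1}\prod_{\ell\mid n}(1-\ell^{2-2r})$ with $\sigma_1$ is
$\sigma_{2r-1}$. When $d=2r$, the Eisenstein series of weight $2r$ thus
takes the place that $E_4$ has in \cite{LR}.
\end{rem}

The theorem can be read in terms of Teichm\"uller curves.

\begin{cor}\label{cor:fields}
There is a constant $b=b(\M)$ such that all but a proportion $o(1)$ of the
primitive surfaces of $\M$ with $n$ squares lie on at most $b$
Teichm\"uller curves, each defined over a number field of degree at
most~$b$.
\end{cor}

\begin{rem}
Small orbits may remain, since proper affine invariant submanifolds of $\M$
provide some. We do not prove that they are the only source of small
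orbits, and our method gives no rate of convergence.
\end{rem}

The orbits in $\mathcal H(2)$ were classified by Hubert \& Leli\`evre
\cite{HL} for prime $n$ and by McMullen \cite{Mc} for all $n$. Their sizes
were found in \cite{LR} and by Bainbridge \cite{Ba}. Lanneau \& Nguyen
\cite{LN1,LN2} classified the orbits in the Prym loci of $\mathcal H(4)$
and $\mathcal H(6)$. In $\mathcal H(1,1)$, Kappes \& M\"oller \cite{KM}
counted surfaces according to the known invariants, and Duryev \cite{Du}
proved irreducibility in a number of cases. The expected answer there is
due to Zmiaikou, and in $\mathcal H(4)$ to Delecroix \& Leli\`evre
\cite[Conjecture~6.8]{MMY}. Jeffreys \& Matheus \cite{JM} review these
conjectures, and record the belief that a primitive orbit which is generic
in a stratum of dimension $d$ has size of order $n^{d-1}$. The form of our
statement, with one giant orbit and a negligible remainder, is that of the
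theorem of Bourgain, Gamburd \& Sarnak on Markoff triples \cite{BGS}.

The classifications just quoted rest on explicit models of the locus at
hand. Affine invariant submanifolds are not classified, so no such model is
available to us. In exchange, theorem~\ref{thm:main} applies at once to
strata of abelian differentials, to the double covers of strata of
quadratic differentials, to loci of branched covers with any monodromy
group, to the gothic locus \cite{MMW}, and to orbit closures yet to be
found.

The proof goes as follows. Cylinders of coprime widths can be twisted
separately without leaving the orbit, a remark which goes back to
\cite{HL}. We use it on surfaces whose imaginary periods are bounded and
whose real periods have size $n$, because there the twists are linear
moves. In section~\ref{sec:conf} we construct one vertical and $d-1$
horizontal families of cylinders whose twists reach every direction. In
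section~\ref{sec:proof} we deduce that a single orbit nearly fills a small
box of such surfaces. This box is a small but fixed proportion of all the
surfaces. In section~\ref{sec:count} we show that it is a fair sample: the
density of an invariant set in the box is its density in $\E_n^\ty$.

\section{Geometric background}\label{sec:geo}

\subsection{Period coordinates}

We replace $\M$ by the normalisation of a component of its preimage in the
stratum with labelled zeros and level $3$ structure. This is a connected
manifold. The replacement splits each type into finitely many types with
the same underlying surfaces. It multiplies countings by a constant, except
on a closed null set, which is negligible by proposition~\ref{prop:equi}
below. Two points are called \emph{equivalent} if their underlying
translation surfaces are in the same $\SL(2,\Z)$-orbit. We have to count
$\E_n^\ty$, and to show that almost all its points are equivalent to one
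another.

Near a base point $S$ with set of zeros $\Sigma$, the real and imaginary
parts $(x,y)$ of the periods identify $\M$ with an open set of $V\times V$,
where $V\subset H^1(S,\Sigma;\R)$ is a rational subspace of dimension $d$.
Let $\Lambda=V\cap H^1(S,\Sigma;\Z)$. The intersection form $\pr\cdot\cdot$
on $V$ has rank $2r$, and its kernel $R$ consists of the purely relative
classes \cite{AEM}. A bar denotes the image in $V/R$. The area is
$\pr xy$, and the square-tiled surfaces are the points of
$\Lambda\times\Lambda$. A pair $(x,y)$ in $\Lambda^2$, or in its profinite
completion $\widehat\Lambda^2$, is \emph{primitive} if the images of $x$
and $y$ in $H^1(S;\Z/\ell\Z)$ are independent for every $\ell$.

A \emph{chart} is a convex open set $\U\subset V\times V$ with a map to
$\M$ which is a local inverse of the period map, $V$ being transported
along some path from the base point. Let $\Gamma\subset\GL(\Lambda)$ be the
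monodromy group, and let $\M(N)$ be the connected cover of $\M$ on which
the monodromy becomes trivial modulo $N$. A square-tiled point of $\M(N)$
has a well defined \emph{residue} in $(\Lambda/N\Lambda)^2$. Lebesgue
measure induces a measure $\mu$ on the locus of area one in $\M(N)$. It is
finite \cite{EM}. As $\M(N)$ is connected, it is ergodic under $\SL(2,\R)$
by the Hopf argument of Masur and Veech \cite{Ma,Ve}. By Moore's theorem it
is then ergodic under each closed noncompact subgroup.

\subsection{Monodromy}

Let $G=\Symp(V/R)\ltimes\Hom(V/R,R)$ be the group of automorphisms of $V$
which preserve the form and fix $R$ pointwise. It is connected and simply
connected. Eskin, Filip \& Wright proved that $\Gamma$ is Zariski dense in
$G$ \cite[Proposition~4.7]{EFW}. By Nori's strong approximation theorem
\cite[\S5]{No}, the closure $\widehat\Gamma$ of $\Gamma$ is therefore open
in $G(\widehat\Z)$.

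By a \emph{functional} we mean a linear form which vanishes on $R$. It is
primitive if it maps $\Lambda$ onto $\Z$, or $\widehat\Lambda$ onto
$\widehat\Z$.

\begin{lem}\label{lem:witt}
The $\widehat\Gamma$-orbits of primitive functionals on $\widehat\Lambda$
are open. Moreover there is an integer $N_0$ such that:
\begin{enumerate}
\item for $\ell\nmid N_0$ the form on $\bar\Lambda$ is nondegenerate modulo
$\ell$, and $\widehat\Gamma$ contains $\prod_{\ell\nmid N_0}G(\Z_\ell)$;
\item two primitive pairs of $\widehat\Lambda^2$ which have the same area
and are congruent modulo $N_0$ lie in the same $\widehat\Gamma$-orbit;
\item for $\ell\mid N_0$, the $\ell$-adic valuation of the gradient of the
area at any primitive pair is smaller than that of $N_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the prime factors of $N_0$ so that (1) holds. At the other primes,
Witt's theorem shows that $G(\Z_\ell)$ is transitive on primitive
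functionals and on primitive pairs of given area. At a prime factor of
$N_0$, Witt's theorem over $\Q_\ell$ shows that the orbit map of a nonzero
functional is a submersion, and that the orbit map of a primitive pair is a
submersion to the corresponding level set of the area. Primitive pairs form
a compact set on which the gradient of the area does not vanish. So (2) and
(3) hold when the exponents in $N_0$ are large enough, (2) being given by
the implicit function theorem.
\end{proof}

We fix this $N_0$ to define types.

\subsection{Classes of cylinders}

Parallel cylinders are always oriented in the same direction. For a
cylinder $c$, let $c^*\in H^1(S,\Sigma;\Z)$ be the class dual to its core,
so that $\pr v{c^*}$ is the value of $v$ on the core. Two cylinders are
\emph{$\M$-parallel} if these functionals are proportional on $V$. A
\emph{class} is an equivalence class $C$ of $\M$-parallel cylinders. It has
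a primitive functional $\gamma$, with $\pr\cdot{c^*}=k_c\gamma$ on $V$ for
positive integers $k_c$, $c\in C$. We write $k(C)$ for their least common
multiple, and $\Tw(C)$ for the rational space of the vectors
$\tau=\sum_{c\in C}a_cc^*$ which belong to $V$. Such a vector satisfies
$\pr\cdot\tau=e\gamma$ with $e=\sum a_ck_c$. Wright's cylinder deformation
theorem \cite{Wr} states that
\[
s_C(x,y)=\sum_{c\in C}\frac{\mathrm{area}(c)}{k_c}\,c^*
\]
belongs to $\Tw(C)$. This is an $\SL(2,\R)$-invariant polynomial function
of $(x,y)$ with rational coefficients.

Suppose that $C$ is vertical, so that $x\in\ker\gamma$. The heights $h_c$
of its cylinders, with the appropriate sign, are linear forms in $x$, and
\[
h_C(x)=\sum_{c\in C}h_c\,c^*
\]
is a projection of $\ker\gamma$ onto $\Tw(C)$ which sends integer vectors
to integer vectors. Adding $\sum a_cc^*$ to $x$ only changes the heights in
$C$. Adding it to $y$ twists each $c$ by $a_c$, and the resulting surface
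depends only on $a_c$ modulo the width of $c$. If $x$ is rational, the
surface is a union of vertical cylinders, and $x=\sum h_cc^*$, the sum
running over all of them. These cylinders are locally constant as functions
of $y$, hence constant when $y$ moves in a convex set within a chart. The
same holds for horizontal classes with $x$ and $y$ exchanged.

A class persists on nearby surfaces of $\M$, where it may be only part of a
class. We call it \emph{stable} if it remains a whole class. The number of
parallel cylinders is bounded, so any class extends to a stable class, with
the same functional, on some nearby surface.

\begin{lem}\label{lem:twist}
Let $C$ be a vertical class of a square-tiled surface. Let $W$ and $W'$ be
the least common multiples of the widths of the vertical cylinders in $C$
and outside $C$. If $s\equiv s'$ modulo $\gcd(W,W')$, then twisting the
former by $sh_c$ and the latter by $s'h_c$ yields an equivalent surface.
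The same holds for horizontal classes.
\end{lem}

\begin{proof}
Apply $(x,y)\mapsto(x,y+jx)$ with $j\equiv s\pmod W$ and
$j\equiv s'\pmod{W'}$.
\end{proof}

\begin{lem}\label{lem:finite}
If $p$ is large enough in terms of $\M$, then on any square-tiled surface
of $\M$, the cores of two vertical cylinders which are not $\M$-parallel
define independent linear forms on $\Lambda/p\Lambda$.
\end{lem}

\begin{proof}
By Filip \cite{Fi}, $\M$ is algebraic. Compactify $\M/\C^*$ by normalising
its closure in the projectivised Hodge bundle over the moduli space of
stable pointed curves with level $3$ structure. Each point of this compact
normal space has a neighbourhood whose trace on $\M/\C^*$ is connected, and
in which every short enough closed hyperbolic geodesic is a vanishing cycle
of the point. The vanishing cycles form a locally constant finite set on
this trace. Finitely many such neighbourhoods cover the space. So the
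lattice $\Lambda$, together with the linear forms given by these vanishing
cycles, falls into finitely many isomorphism classes. Finally, stretching a
square-tiled surface horizontally makes all its vertical cores
hyperbolically short, and does not change the linear forms they define.
\end{proof}

\subsection{Cylinders on a generic surface}

Fix a point $z_*=(x_*,y_*)$ near the base point with the following
properties. Its coordinates are algebraically independent over $\Q$. Its
vertical flow is uniquely ergodic and has no saddle connection. For every
$N$, its orbit under $\diag(e^t,e^{-t})$ visits, up to scaling, each open
subset of $\M(N)$ at arbitrarily large times. Almost every point will do,
by ergodicity and \cite{KMS}.

\begin{lem}\label{lem:transport}
Let $C$ be a stable class on a surface in some chart, let $g_0\in\Gamma$
and $N\geq1$. Then $z_*$ has stable classes, with directions arbitrarily
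close to the vertical, whose data $(\gamma,(k_c),\Tw,s)$ are the images of
those of $C$ by elements $g\in\Gamma$ with $g\equiv g_0\pmod N$.
\end{lem}

\begin{proof}
The class $C$ is stable on an open cone, in which we may assume that its
direction stays away from the horizontal. Lift this cone to the sheet of
$\M(N)$ given by $g_0$. Pull $C$ back to $z_*$ from late visits of the
geodesic to this lift.
\end{proof}

We denote such a class by $gC$.

\begin{lem}\label{lem:limit}
Let $z_j\to z_*$, and let $C_j$ be a class of $z_j$ whose direction tends
to the vertical. If $\tau_j\in\Tw(C_j)$ has positive coefficients, then the
line $\R\tau_j$ tends to $\R x_*$.
\end{lem}

\begin{proof}
The lengths of the cores tend to infinity. Any limit of the uniform
probability measures on these cores is invariant under the vertical flow of
$z_*$, so it is the normalised area. Hence the number of crossings per unit
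length of a core with an edge $\sigma$ of a fixed triangulation tends to
$|x_*(\sigma)|/\pr{x_*}{y_*}$. This says that $c^*$, divided by the length
of the core, tends to $\pm x_*/\pr{x_*}{y_*}$. The sign is the same for all
$c\in C_j$.
\end{proof}

\section{Countings and distribution of invariant sets}\label{sec:count}

\subsection{Countings by type}

We use the following elementary bound. For $D\geq3$, $A,B\geq1$ and any
integer $j$,
\begin{equation}\label{eq:elem}
\#\{(a,b)\in(\Z^D\setminus0)^2\colon |a|\leq A,\ |b|\leq B,\ a\cdot b=j\}
\ll(AB)^{D-1}.
\end{equation}
Indeed, suppose $A\leq B$, and let $a$ be a multiple of the primitive
vector $a_0$. The lattice orthogonal to $a_0$ has covolume $|a_0|$ and is
generated by vectors of length $O(|a_0|)$. So there are $O(B^{D-1}/|a_0|)$
vectors $b$, and we sum over $a$.

For a multiple $N$ of $N_0$ and a residue $\zeta$ modulo $N$, let
$\E_n(\zeta)$ be the set of primitive points of $\M(N)$ with $n$ squares
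and residue $\zeta$.

\begin{prop}\label{prop:equi}
For $\psi$ continuous with compact support on $\M(N)$,
\begin{equation}\label{eq:equi}
\sum_{z\in\E_n(\zeta)}\psi(z/\sqrt n)=
\Bigl(\mathfrak S_n(\zeta)\int\psi\,d\mu+o(1)\Bigr)n^{d-1},
\end{equation}
where $\mathfrak S_n(\zeta)$ is bounded. For each $\varepsilon>0$, some
compact set contains all but a proportion $\varepsilon$ of the points
$z/\sqrt n$, for all $n$. Finally, $\#\E_n^\ty$ has the asymptotic
behaviour stated in theorem~\ref{thm:main}.
\end{prop}

\begin{proof}
In a chart, we count solutions of $\pr xy=n$. This is a nondegenerate
indefinite quadratic form in $4r\geq8$ variables, and the other variables
are free. With a fixed weight and congruence conditions to a fixed modulus,
the circle method \cite{Bi,HB} gives the product of the local densities
times $n^{d-1}$, up to $o(n^{d-1})$. This allows us to impose primitivity
at any fixed finite set of primes.

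If a surface is not primitive at $\ell$, its absolute periods lie in one of
the $\ell+1$ sublattices of index $\ell$ in $\Z+i\Z$. Write them in a
reduced basis of this sublattice, whose two lengths have product of order
$\ell$. By \eqref{eq:elem}, there are $O(\ell^{2-2r}n^{d-1})$ such points
in the support of $\psi$. This is summable over $\ell$, which proves
\eqref{eq:equi}, with $\mathfrak S_n(\zeta)$ the product of the densities
of primitive solutions.

For $\ell\nmid N_0$ the density is $1-\ell^{-2r}$ if $\ell\nmid n$, and
$(1-\ell^{-2r})(1-\ell^{2-2r})$ if $\ell\mid n$, when no congruence is
imposed at $\ell$. For $N=N_0$ and $\ell\mid N_0$, part (3) of
lemma~\ref{lem:witt} and Hensel's lemma show that the density is the same
for all the values $n$ taken by the area on the class $\zeta$. Moreover
$\zeta$ determines whether $\ell$ divides $n$.

It remains to see that no mass escapes. By Minsky \& Weiss \cite{MW}, there
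is a compact set $K$ of mass at least $1-\varepsilon$ for every
$\SL(2,\R)$-invariant probability measure. Let $F$ be a compact subset of a
fundamental domain of $\SL(2,\Z)$ in $\SL(2,\R)$, with half of its measure.
Apply the bound to the closed orbit through $z/\sqrt n$. It shows that a
proportion at least $1-2\varepsilon$ of the $\SL(2,\Z)$-orbit of
$z/\sqrt n$ lies in $F^{-1}K$. The points of a given residue form a
proportion of this orbit which is zero or bounded below.
\end{proof}

\subsection{A bilinear estimate}

Let $X$ tend to infinity along a sequence. Consider uniformly bounded real
functions $F=F_X$ on $\Lambda$, supported in a ball of radius $O(X)$. We
call $F$ \emph{uniform} if $\sum F(u)\varphi(u/X)=o(X^d)$ for each
continuous $\varphi$, the sum running over any fixed residue class.

\begin{lem}\label{lem:bil}
Let $F$ and $F'$ be two such families of functions. Suppose that $F$ is
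uniform and that $|\bar u|\gg X$ on its support. Then, uniformly in the
integer $j$,
\[
\sum_{\pr uv=j}F(u)F'(v)=o(X^{2d-2}).
\]
\end{lem}

\begin{proof}
We use Linnik's dispersion method. After a partition of unity, we can
choose a basis $(e_i)$ of $\Lambda$ such that
$u^\circ=(\pr u{e_i})_{i\leq4}\in\Z^4$ is a linear function of $u$ of rank
four, with $|u^\circ|\gg X$ on the support of $F$. Fix the last $d-4$
coordinates of $v$, and call $v^\circ$ the first four. We must show that
the remaining sum $T$ is $o(X^{d+2})$.

Cut the range of $u$ into $O(\eta^{-d})$ cubes of side $\eta X$, with
$\eta$ small and fixed. For each cube, only $O(\eta X^4)$ values of
$v^\circ$ occur. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
T^2\ll\eta^{1-d}X^4\sum_{u,u'}F(u)F(u')\,\nu(u,u').
\end{equation}
Here $u$ and $u'$ lie in the same cube, and $\nu(u,u')$ counts the
$v^\circ$ in a ball of radius $O(X)$ with $\pr uv=\pr{u'}v=j$. Put
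$h=u'-u$. Each pair $(u^\circ,h^\circ)$ comes from
$O(\eta^{d-4}X^{2d-8})$ pairs $(u,u')$.

If $u^\circ$ and $h^\circ$ are multiples of the same primitive vector $a$,
then $\nu\ll X^3/|a|$. Summed over such $(u^\circ,h^\circ)$, this bound
gives $O(X^6)$, which is negligible.

Otherwise, let $L\subset\Z^4$ be the lattice of rank two orthogonal to
$u^\circ$ and $h^\circ$. Its covolume is $|u^\circ\wedge h^\circ|/g$, where
$g$ is the greatest common divisor of the coordinates of
$u^\circ\wedge h^\circ$. Let $a$ be a shortest vector of $L$, so that
$|a|\ll\sqrt\eta X$. Then
\[
\nu=\omega\sigma+O(X/|a|).
\]
In this formula, $\omega$ is the area of the disc of real solutions divided
by $|u^\circ\wedge h^\circ|$, while $\sigma=g$ if the two equations have an
integer solution and $\sigma=0$ if not. For given $a$ there are
$O(X^3/|a|)$ vectors $u^\circ$. By \eqref{eq:elem}, there are
$O((A\eta X)^3)$ pairs $(a,h^\circ)$ with $|a|\leq A$. Summing over dyadic
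values of $A$, we find that the errors add up to $O(\eta^{7/2}X^8)$ over
all $(u^\circ,h^\circ)$. They contribute $O(\eta^{1/2}X^{2d+4})$ to
\eqref{eq:cs}.

It remains to show that $\sum F(u)F(u')\omega\sigma=o(X^{2d})$ for fixed
$\eta$. Let $\theta>0$ be small. Multiply $\omega$ by a continuous cutoff
function of $|u^\circ\wedge h^\circ|/X^2$, equal to $0$ below $\theta/2$
and to $1$ above $\theta$. Replace $\sigma$ by $Q^{-2}$ times the number of
solutions $v^\circ$ modulo $Q$. This number is at most $g$, and equals
$\sigma$ if $g\mid Q$. If $\covol L\geq\theta X^2$ then $g\ll1/\theta$, so
for a suitable $Q=Q(\theta)$ these changes affect only the pairs with
$\covol L<\theta X^2$, each by $O(X^2/\covol L)$. There are $O(\Delta^4)$
primitive sublattices of rank two of $\Z^4$ with covolume of order $\Delta$
\cite{Sc}. Each contains $O((X^2/\Delta)^2)$ independent pairs of vectors
of length $O(X)$. The total change is therefore
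\[
\ll X^{2d-8}\sum_{\Delta\ll\theta X^2\text{ dyadic}}
\Delta^4(X^2/\Delta)^3\ll\theta X^{2d}.
\]
The new kernel is the product of a $Q$-periodic function of $(u,u')$ and of
a function of $(u/X,u'/X)$ taken from a bounded equicontinuous family. As
$F$ is uniform, it contributes $o(X^{2d})$. Let $\theta$, and then $\eta$,
tend to zero.
\end{proof}

\subsection{Invariant sets near the cusps}

For a surface $z=(x,y)$ with $n$ squares, let $\hat z=(x/n,y)$, a surface
of area one. Conditions on $\hat z$ are conditions on the horizontal
cylinder decomposition of $z$. The next proposition says that invariant
sets are asymptotically independent of such conditions. It may be compared
with the independence of horizontal and vertical decompositions proved in
\cite{DGZZ} for surfaces with at most $n$ squares.

\begin{prop}\label{prop:indep}
Let $B_n\subset\E_n^\ty$ be $\SL(2,\Z)$-invariant, and let
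$\beta_n=\#B_n/\#\E_n^\ty$. Let $N$ be a multiple of $N_0$, let $\zeta$ be
a residue modulo $N$ of type $\ty$, and let $\theta$ be continuous with
compact support on $\M(N)$. Then
\[
\sum_{z\in\E_n(\zeta),\ z\text{ above }B_n}\theta(\hat z)
=\beta_n\sum_{z\in\E_n(\zeta)}\theta(\hat z)+o(n^{d-1}).
\]
\end{prop}

\begin{proof}
Let $f=\mathbf 1_{B_n}-\beta_n\mathbf 1_{\E_n^\ty}$, regarded as a function
on the square-tiled points of area $n$ of every cover. We must bound
$\sum_{z\equiv\zeta}f(z)\theta(\hat z)$.

\emph{First step.} We claim that, for every level and every residue
$\zeta'$, and for every continuous $\psi$ with compact support,
\begin{equation}\label{eq:macro}
\sum_{z\equiv\zeta'}f(z)\psi(z/\sqrt n)=o(n^{d-1}).
\end{equation}
By lemma~\ref{lem:witt}, the residues which occur above $\E_n^\ty$ are
permuted transitively by deck transformations and $\SL(2,\Z)$. These
preserve $f$, so $f$ has sum zero on each residue. Consider a weak limit of
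the measures $n^{1-d}\sum_{z\equiv\zeta'}f(z)\delta_{z/\sqrt n}$. By
proposition~\ref{prop:equi}, it has a bounded density with respect to
$\mu$, and total mass zero. It is invariant under a congruence subgroup of
$\SL(2,\Z)$, which acts ergodically. So it vanishes.

\emph{Second step.} By proposition~\ref{prop:equi} and a partition of
unity, it is enough to treat the sum with an extra weight
$\psi(z/\sqrt n)$ supported in a small product chart. In such a chart,
$\theta(\hat z)$ is uniformly close to a function $F(y)$ of $y$ alone. To
see this, use the Finsler norm
\[
\|v\|_{(x,y)}=\sup_\sigma\frac{|v(\sigma)|}{|x(\sigma)+iy(\sigma)|}
\]
of \cite{AGY}, where $\sigma$ runs over saddle connections. The map
$z/\sqrt n\mapsto\hat z$ is $\diag(n^{-1/2},n^{1/2})$. It does not increase
the norm of real tangent vectors. So it maps a short segment on which $y$
is constant to a short path, and $\theta$ is uniformly continuous. We are
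reduced to showing that, for any bounded functions $F=F_n$,
\begin{equation}\label{eq:goal}
\sum_{z\equiv\zeta}f(z)\Phi(z)=o(n^{d-1}),\qquad
\text{where }\Phi(z)=\psi(z/\sqrt n)F(y).
\end{equation}

\emph{Third step.} Cut $\Lambda$ into cells, each the intersection of a
cube of side $\sqrt n/j$ with a class modulo $j!$. For fixed $j$,
\eqref{eq:macro} gives \eqref{eq:goal}, uniformly for $F$ constant on
cells. This remains true if $j$ tends to infinity slowly enough with $n$.
After subtracting from $F$ its averages on these cells, we may assume that
$F$ is uniform, with $X=\sqrt n$.

Let $A(x,y)=(x,y+Nx)$. It preserves $f$ and residues. So we may replace
$\Phi$ in \eqref{eq:goal} by $K^{-1}\sum_{k<K}\Phi\circ A^k$, with $K$
large and fixed. By the Cauchy--Schwarz inequality, it suffices to prove
\[
\sum_{z\equiv\zeta}\Phi(z)\Phi(A^kz)=o(n^{d-1})
\]
for each $k\geq1$, the sum running over all square-tiled points of area
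$n$. If both $z/\sqrt n$ and $A^kz/\sqrt n$ are in the support of $\psi$,
then the second coordinate of $A^kz$ in our chart is $g(y+kNx)$, where
$g\in\Gamma$ is locally constant and takes finitely many values. Put $u=y$
and $v=y+kNx$. For each $g$ we obtain a sum of $F(u)F(gv)$ over the
solutions of $\pr uv=-kNn$, with a continuous weight and fixed congruence
conditions. Approximate the weight uniformly by sums of products, and apply
lemma~\ref{lem:bil}.
\end{proof}

\section{A configuration of cylinders}\label{sec:conf}

\subsection{Statement}

Put $m=d-1$. We look for a vertical class $C$ such that suitable twists of
$C$ make $m$ other classes horizontal, one at a time. The amounts of
twisting have to be integers, which is the delicate point.

\begin{prop}\label{prop:conf}
Let $(\hat x,\hat y)\in\widehat\Lambda^2$ be a limit of period coordinates
of primitive surfaces of $\M$, and let $\nu=\pr{\hat x}{\hat y}$. There
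exist
\begin{itemize}
\item a chart $\U$ and a point $(x_0,y_0)\in\U$ of area one with a stable
vertical class $C$, of functional $\gamma$,
\item a vector $\tau\in\Tw(C)\cap\Lambda$ with $\pr\cdot\tau=e\gamma$,
$e\neq0$,
\item primitive functionals $\gamma_1,\dots,\gamma_m$ with
$\gamma_i(\tau)\neq0$,
\item an even multiple $N_1$ of $N_0$, and a coset $\Y$ of a subgroup of
finite index of $\Lambda$,
\end{itemize}
with the following properties. Write $H=\ker\gamma$, $k=k(C)$,
$w=\gamma(y_0)$ and
\[
y^i=y-\frac{\gamma_i(y)}{\gamma_i(\tau)}\,\tau .
\]
\begin{enumerate}
\item The point $(x_0,y_0^i)$ lies in $\U$ and has a stable horizontal
class $C_i$ of functional $\gamma_i$.
\item Let $\lambda_i=\gamma(\sigma_i)y^i-\gamma(y)\sigma_i$, where
$\sigma_i=h_{C_i}(y^i)$. For $y=y_0$, any $m-1$ of the $\lambda_i$ form a
basis of $H\cap y^\perp$, and the restrictions of the $\gamma_i$ to this
space are pairwise independent.
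\item The number $w$ is a nonzero integer, and every prime factor of $ekw$
divides $N_1$. For infinitely many primes $p$, there is $y\in\Y$ with
$\gamma(y)=wp$.
\item Each $y\in\Y$ satisfies $y\equiv\hat y\pmod{N_1}$ and
$y^i-y\in kw\Z\tau$.
\item If $y\in\Y$, $\ell\mid N_1$, and $n$ is close enough to $\nu$ in
$\Z_\ell$, there is $x\in\Lambda\otimes\Z_\ell$ with $\gamma(x)=0$,
$\pr xy=n$ and $x\equiv\hat x\pmod{N_1}$.
\end{enumerate}
\end{prop}

\begin{rem}
The vectors $\lambda_i$ lie in $H\cap y^\perp$ for every $y$. Indeed
$\gamma(y^i)=\gamma(y)$, so $\lambda_i\in H=\tau^\perp$, and
$\gamma_i(y^i)=0$, so $\lambda_i$ is orthogonal to $y^i$. Note also that
$\gamma_i(\lambda_i)=0$.
\end{rem}

The rest of this section proves proposition~\ref{prop:conf}.

\subsection{Small primes}\label{sec:small}

On each surface of the sequence which converges to $(\hat x,\hat y)$, pick
a horizontal class and a vertical class. Along a subsequence, their
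functionals converge to primitive functionals $\hat\alpha$ and $\hat\beta$
on $\widehat\Lambda$, with
\[
\hat\alpha(\hat y)=\hat\beta(\hat x)=0.
\]
The $\widehat\Gamma$-orbits of $\hat\alpha$ and $\hat\beta$ are open, so
they contain the functionals of two stable classes $A$ and $B$. Choose
$\tau_B\in\Tw(B)\cap\Lambda$ with positive coefficients. This defines $e$,
and we put $k=k(B)$ and $N_1=d!\,ekN_0$.

At each $\ell\mid N_1$, perturb $\hat\beta$ and then $\hat\alpha$, keeping
the two equations above and staying in the same orbits. We can arrange that
$\hat\beta(\hat y)\neq0$, and then that $\hat\alpha$ and $\hat\beta$ are
not orthogonal for the dual symplectic form.

Let $N_2$ be a high power of $N_1$, and suppose that
\begin{equation}\label{eq:cong}
\gamma_i\equiv\hat\alpha,\quad\gamma\equiv\hat\beta,\quad
y\equiv\hat y\pmod{N_2},\qquad\pr\cdot\tau=e\gamma.
\end{equation}
For $\ell\mid N_1$, the numbers $\gamma(y)$ and $\gamma_i(\tau)$ then have
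finite $\ell$-adic valuations which do not depend on $N_2$, whereas $N_2$
divides $\gamma_i(y)$. So we can fix $N_2$ in such a way that
\eqref{eq:cong} implies
\begin{equation}\label{eq:smallint}
\gamma_i(y)\in k\,\gamma(y)\gamma_i(\tau)\Z_\ell\qquad(\ell\mid N_1).
\end{equation}
The map $x\mapsto(\hat\beta(x),\pr x{\hat y})$ has rank two at these
primes, as $\hat\beta(\hat y)\neq0$, and it sends $\hat x$ to $(0,\nu)$.
So, for $N_2$ high enough, \eqref{eq:cong} also implies~(5).

\subsection{The horizontal classes}

Let $P$ be the plane spanned by $x_*$ and $y_*$.

\begin{lem}\label{lem:hor}
The surface $z_*$ has stable classes $C_1,\dots,C_m$, with functionals
$\gamma_i\equiv\hat\alpha\pmod{N_2}$, such that any $m-1$ of the vectors
$s_{C_i}(z_*)$ form a basis of $V/P$, and any two are independent modulo
$P+R$.
\end{lem}

\begin{proof}
For the class $gA$, the vector in question is $g\,s_A(g^{-1}z_*)$. Regard
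this as a function of $g\in G$. If $g$ preserves $P$, it equals
$g\,s_A(z_*)$, since $s_A$ is $\SL(2,\R)$-invariant. The image of
$s_A(z_*)$ in $V/R$ is a nonzero multiple of a rational vector. As $z_*$ is
generic and $r\geq2$, the vector $s_A(z_*)$ lies neither in $P+R$ nor in
$P^\perp$. Its orbit under the stabiliser of $P$ is then
$(P\setminus0)+(P^\perp\setminus R)$, which is open in $V$.

The required independence is the nonvanishing at $z=z_*$ of a polynomial
$\Delta(g_1,\dots,g_m;z)$, which we take with integer coefficients in $z$
and in the entries of the $g_i^{\pm1}$. We have just seen that $\Delta$ is
not identically zero. The condition modulo $N_2$ holds on a coset of a
subgroup of finite index of $\Gamma$, which is Zariski dense in $G$. So we
can choose the $g_i$ in this coset with $\Delta(g_1,\dots,g_m;\cdot)\neq0$.
This polynomial in $z$ is nonzero modulo some multiple $N$ of $N_2$. By
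lemma~\ref{lem:transport}, after changing the $g_i$ within their classes
modulo $N$, the $g_iA$ are classes of $z_*$. The polynomial is still
nonzero, so it does not vanish at $z_*$.
\end{proof}

\subsection{The vertical class}

\begin{lem}\label{lem:ver}
There are surfaces arbitrarily close to $z_*$ with a stable class $C$
arbitrarily close to the vertical, and a vector $\tau\in\Tw(C)\cap\Lambda$
with positive coefficients, such that:
\begin{itemize}
\item $k(C)=k$, $\pr\cdot\tau=e\gamma$ and
$\gamma\equiv\hat\beta\pmod{N_2}$;
\item a prime $\ell\nmid N_1$ divides at most one of the $\gamma_i(\tau)$,
and if it divides $\gamma_i(\tau)$, then $\gamma$ and $\gamma_i$ are
independent modulo $\ell$.
\end{itemize}
\end{lem}

\begin{proof}
The second condition involves all primes, so lemma~\ref{lem:transport} does
not suffice. We build an arithmetic progression of candidates
$\tau_0+j\delta$, and sieve it.

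Take a class $B_0=g_0B$ of $z_*$ with functional
$\gamma_0\equiv\hat\beta\pmod{N_2}$, and let $\tau_0=g_0\tau_B$. By
\S\ref{sec:small}, $\gamma_i(\tau_0)\neq0$ for $i\geq1$. Consider the
following conditions on a vector $\delta$:
\begin{equation}\label{eq:generic}
\begin{gathered}
\gamma_a(\tau_0)\gamma_b(\delta)\neq\gamma_b(\tau_0)\gamma_a(\delta)
\qquad(1\leq a<b\leq m),\\
\gamma_0,\ \gamma_a,\ \pr\cdot\delta\text{ are independent}
\qquad(1\leq a\leq m).
\end{gathered}
\end{equation}
They hold outside finitely many proper subspaces, because
$\gamma_0,\dots,\gamma_m$ are pairwise independent and $2r\geq4$. Let
$\mathcal S$ consist of the primes $\ell\nmid N_1$ which divide
$\prod_{i\geq1}\gamma_i(\tau_0)$, together with one large prime $\ell_0$.
All of them exceed $d=m+1$. By lemmas~\ref{lem:witt} and
\ref{lem:transport}, $z_*$ has an almost vertical class $B'=g'B$ such that
$\tau'=g'\tau_B$ satisfies \eqref{eq:generic} modulo $\ell_0$, and
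\[
\gamma_i(\tau')\not\equiv0\pmod\ell\qquad(0\leq i\leq m,\ \ell\in\mathcal S).
\]
Let $\gamma'$ be the functional of $B'$.

Rotate $z_*$ slightly to make $B'$ vertical, and approximate the result by
a rational point $(x_1,y_1)$ on which $B_0$ and $B'$ persist. By weak
approximation, we can choose $x_1\in\ker\gamma'$ to be $\ell$-adically
close to $\tau'$ for each $\ell\in\mathcal S$. This fixes the vertical
cylinders $c$ and their heights $h_c$. Their signed widths are
$w_c=\pr{y_1}{c^*}$. For $c\notin B'$ these linear forms in $y_1$ are not
proportional to $\gamma'$. So we can choose $y_1$ such that
$h_c\gamma'(y_1)/w_c\in\ell\Z_\ell$ for all $c\notin B'$ and
$\ell\in\mathcal S$.

There is now an integer $b$, prime to $\mathcal S$, such that all the
numbers $n_c=bk\gamma'(y_1)h_c/w_c$ are integers. The corresponding
multitwist is an affine automorphism of $(x_1,y_1)$. It acts on cohomology
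by
\[
Dv=v+\sum_cn_c\pr v{c^*}c^*.
\]
Grouping the terms by classes, we see that $D$ preserves $V$. Hence $D$
belongs to $G(\Z)$ and maps stable classes to stable classes. For
$\ell\in\mathcal S$ and $v\in\Lambda$,
\[
Dv\equiv v+bk\,\gamma'(v)h_{B'}(x_1)\equiv v+bk\,\gamma'(v)\tau'\pmod\ell.
\]
Since $\gamma'(\tau_0)=-\gamma_0(\tau')$, the vector
$\delta=D\tau_0-\tau_0$ is a nonzero multiple of $\tau'$ modulo each
$\ell\in\mathcal S$. In particular it satisfies \eqref{eq:generic} modulo
$\ell_0$, hence over $\Q$, hence modulo every prime outside a finite set
$\mathcal S'$.

Let $C=D^jB_0$ and $\tau=D^j\tau_0=\tau_0+j\delta$. For large $j$, the
direction of $C$ is close to the vertical. Take $j$ divisible by $N_2$ and
by the primes of $\mathcal S'\setminus\mathcal S$. For $\ell\in\mathcal S$,
let $j$ avoid the $m$ residues for which $\ell$ divides some
$\gamma_i(\tau)$. Then a prime $\ell\nmid N_1$ which divides some
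$\gamma_i(\tau)$ is not in $\mathcal S'$. So \eqref{eq:generic} holds
modulo $\ell$, and this gives the second condition.
\end{proof}

\subsection{End of the construction}

The surface $z_*$ has no vertical cylinder, so each $C_i$ is horizontal on
$(x_*,y_*+t_ix_*)$ for some real $t_i$. Let $\U$ be a chart around a
segment of the line $t\mapsto(x_*,y_*+tx_*)$ containing $z_*$ and these
points. Take a surface from lemma~\ref{lem:ver}, and rotate it slightly
into a point $(x_0,y_0)$ at which $C$ is vertical.

Let the approximations in that lemma become finer. By
lemma~\ref{lem:limit}, $\R\tau$ tends to $\R x_*$. Hence $y_0^i$ tends to
$y_*+t_ix_*$, which gives (1). Also $H\cap y_0^\perp$ tends to $P^\perp$,
and $\R\lambda_i$ tends to the line spanned by the component of
$s_{C_i}(z_*)$ in $P^\perp$. Since $\gamma_i$ is proportional to
$\pr\cdot{s_{C_i}(z_*)}$, lemma~\ref{lem:hor} gives (2).

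Fix such a surface. Let $|w|$ be the integer whose valuation at each
$\ell\mid N_1$ is that of $\hat\beta(\hat y)$, and which has no other prime
factor. Give $w$ the sign of $\gamma(y_0)$. Acting by a positive diagonal
matrix, which preserves (1) and (2), we make $\gamma(y_0)=w$ and the area
one.

Let $N_3=N_2\prod_i|\gamma_i(\tau)|$. We define $\Y$ as the class modulo
$N_3$ of a vector $\tilde y$, given prime by prime. For $\ell\mid N_1$,
take $\tilde y=\hat y$. Any other prime factor of $N_3$ divides exactly one
$\gamma_i(\tau)$. There, lemma~\ref{lem:ver} allows us to take
$\gamma_i(\tilde y)=0$ and $\gamma(\tilde y)=1$. Together with
\eqref{eq:smallint}, this gives (4), and (5) was obtained in
\S\ref{sec:small}. Finally $\gamma(\tilde y)/w$ is a unit modulo $N_3/w$,
so Dirichlet's theorem gives (3). This proves
proposition~\ref{prop:conf}.

\section{Proof of the main theorem}\label{sec:proof}

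Fix a type $\ty$, a small $\varepsilon>0$, and a sequence of integers
$n\to\infty$ with $\E_n^\ty$ not empty. By proposition~\ref{prop:equi}, it
is enough to find a subsequence along which one equivalence class contains
a proportion $1-O(\varepsilon)$ of $\E_n^\ty$, with an implied constant
depending only on $d$. We pass to subsequences freely.

Pick a surface in each $\E_n^\ty$. We may assume that their periods
converge to some $(\hat x,\hat y)\in\widehat\Lambda^2$, so that $n\to\nu$
in $\widehat\Z$. Apply proposition~\ref{prop:conf}. Choose bounded convex
neighbourhoods $\Omega$ of $x_0$ in $H$, and $\Omega'$ of $y_0$ in
$\gamma^{-1}(w)$, such that $C$ is stable and (1), (2) hold throughout
$\Omega\times\Omega'$. Shrink $\Omega'$ so that the slices
$\{x\in\Omega\colon\pr xy=1\}$, for $y\in\Omega'$, have volume bounded
below.

\subsection{Vertical twists}

Let $p$ be a large prime as in (3). We may assume that $p$ divides all our
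$n$ or none of them. Let $\Y_p$ be the set of $y\in\Y\cap p\Omega'$ such
that $\gamma$ and $\pr\cdot y$ are independent modulo $p$. The last
condition removes $O(p^{d-3})$ vectors, so $\#\Y_p\gg p^{d-1}$. Define a
lattice in $H$ by
\[
L=\begin{cases}
\{x\in H\cap\Lambda\colon h_C(x)\in\Z\tau+p\Lambda\}&\text{if }p\nmid n,\\
\Z\tau+p(H\cap\Lambda)&\text{if }p\mid n,
\end{cases}
\]
and, for $y\in\Y_p$, let
\[
\X(y)=\Bigl\{x\in L\cap\frac np\Omega\colon
\pr xy=n,\ x\equiv\hat x\pmod{N_1}\Bigr\}.
\]
Write $S(x,y)$ for the surface with coordinates $(x,y)$ in the chart
$\diag(n/p,p)\U$. For $x\in\X(y)$, it is square-tiled with $n$ squares, and
so are the $S(x,y^i)$. Call $x$ \emph{good} if $h_C(x)\not\equiv0\pmod p$
and if no vertical cylinder of $S(x,y)$ outside $C$ has width divisible
by~$p$.

\begin{lem}\label{lem:good}
If $x$ is good, then $S(x,y)$ is equivalent to each $S(x,y^i)$. If $p$ is
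large enough in terms of $\varepsilon$ and of the configuration, then for
all large $n$ there is $y\in\Y_p$ such that $\X(y)$ is not empty and a
proportion at least $1-\varepsilon$ of it is good.
\end{lem}

\begin{proof}
We have $y^i=y+t\tau$ with $kw\mid t$. Also $h_C(x)\equiv u\tau\pmod p$,
where $u$ is prime to $p$. In lemma~\ref{lem:twist} we have $W=k|w|p$, and
$\gcd(W,W')$ divides $kw$. Apply that lemma with $s'=0$ and with a multiple
$s$ of $kw$ such that $su\equiv t\pmod p$. Then
$sh_C(x)\equiv t\tau\pmod W$, so the twisted surface is $S(x,y^i)$.

In the rest of the proof, implied constants do not depend on $p$, and $n$
is large in terms of $p$. Let $y\in\Y_p$. There is $v\in H\cap\Lambda$ with
$\pr vy$ prime to $p$. We check prime by prime that the linear conditions
defining $\X(y)$ have a solution in $L$. For $\ell\mid N_1$ this is (5).
Since $\pr\tau y=-ewp$, a multiple of $\tau$ is a solution at each
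$\ell\nmid N_1p$, and also at $p$ if $p\mid n$. If $p\nmid n$, we use a
multiple of $v-h_C(v)\in L$, whose product with $y$ is prime to $p$.

Let $J=[H\cap\Lambda:L]$ and $T=(n/p)^{d-2}/J$. Put $q=p$ if $p\mid n$, and
$q=1$ if not, so that $q$ divides $\pr xy$ for all $x\in L$. The lattice
\[
\Lambda_0=L\cap N_1\Lambda\cap y^\perp
\]
has covolume $O(Jp/q)$ in $H\cap y^\perp$. Therefore
\begin{equation}\label{eq:lower}
\#\X(y)\gg Tq/p,\qquad\sum_{y\in\Y_p}\#\X(y)\gg Tq\,p^{d-2}.
\end{equation}
The vector $N_1(\pr vy\tau-\pr\tau yv)$ lies in $\Lambda_0$, and its image
by $h_C$ is nonzero modulo $p$. So the condition $h_C(x)\equiv0\pmod p$
holds for a proportion $1/p+o(1)$ of $\X(y)$.

For the condition on widths, we fix $x$ modulo $\R\tau$ and let $y$ vary.
The set $L\cap\frac np\Omega$ meets $O(T)$ classes modulo $\R\tau$. Each
class contains at most one point of each $\X(y)$, and determines the cores
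of the vertical cylinders $c$ outside $C$, of which there are $O(1)$. If
$p$ divides the width of $c$, then
\[
\gamma(y)\equiv0,\qquad\pr y{c^*}\equiv0,\qquad\pr xy\equiv n\pmod p.
\]
The third congruence depends only on the class of $x$. The first two are
independent by lemma~\ref{lem:finite}. If $p\nmid n$, the third is either
independent of them or incompatible with them. In both cases this leaves
$O(q\,p^{d-3})$ vectors $y$. So there are $O(Tq\,p^{d-3})$ such pairs
$(x,y)$ in all. By \eqref{eq:lower}, the proportion of pairs which are not
good is $O(1/p)$.
\end{proof}

We fix such a $p$. As $\Y_p$ is finite, we may also fix $y$. The set
$\X=\X(y)$ is then the trace of a coset of the fixed lattice $\Lambda_0$ on
the dilate by $n$ of a fixed convex set of dimension $d-2$. From now on,
implied constants may depend on $p$ and $y$, except those in
$O(\varepsilon)$.

\subsection{Horizontal twists}

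The cores of the horizontal cylinders of $S(x,y^i)$ do not depend on
$x\in\X$ or on $n$. Let $g_i(x)$ be the number $\gcd(W,W')$ of
lemma~\ref{lem:twist} for the class $C_i$ of this surface. Adding
$s\lambda_i$ to $x$ twists the cylinders of $C_i$ by
$s(\gamma(\sigma_i)-\gamma(y))h_c$, and the other ones by
$s\gamma(\sigma_i)h_c$. Lemmas~\ref{lem:twist} and \ref{lem:good} give the
basic move:
\begin{equation}\label{eq:move}
\begin{gathered}
\text{if $x$ and $x+s\lambda_i$ are good points of $\X$ and $g_i(x)\mid s$,}\\
\text{then $S(x,y)$ and $S(x+s\lambda_i,y)$ are equivalent.}
\end{gathered}
\end{equation}
When $n$ has many prime factors, $g_i(x)$ need not be bounded for most $x$.
The next lemma isolates this difficulty.

\begin{lem}\label{lem:gcd}
For each large enough $K$, there is a power $Q_0$ of $K!$ with the
following property. Let $Q$ be the product of the primes $\ell\mid n$ with
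$K<\ell\leq\frac1{10}\log n$. For large $n$, all but a proportion
$\varepsilon$ of the $x\in\X$ satisfy
\begin{equation}\label{eq:div}
g_i(x)\mid Q_0\gcd(\gamma_i(x),Q)\qquad(1\leq i\leq m).
\end{equation}
Moreover, $S(x,y)$ is primitive for at least half of the $x\in\X$.
\end{lem}

\begin{proof}
Widths are nonzero integers of size $O(n)$, and $\gamma_i$ is nonzero on
$\Lambda_0$. So the proportion of $x\in\X$ with $\ell^a\mid\gamma_i(x)$ is
$O(\ell^{-a})$, uniformly in $\ell$ and $a$. Likewise, if two widths are
independent on $\Lambda_0$, then $\ell$ divides both for a proportion
$O(\ell^{-2})$.

Let $c\notin C_i$ be a horizontal cylinder of $S(x,y^i)$ whose width is not
independent of $\gamma_i$ on $\Lambda_0$. Then
$\pr\cdot{c^*}=a\gamma_i+b\pr\cdot y+b'\gamma$ on $V$, with rational
coefficients. If $b$ were zero, evaluating at $y^i$ would give $b'=0$, and
$c$ would belong to $C_i$. So $b\neq0$, and a large prime which divides
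both $\gamma_i(x)$ and the width of $c$ divides $n$.

Now discard the $x$ for which, for some $i$ and some $\ell>K$, either
$\ell^2\mid\gamma_i(x)$, or $\ell\mid g_i(x)$ and $\ell\nmid n$. They form
a proportion $O(1/K)$. Discard also those for which some $\gamma_i(x)$ has
a prime factor $\ell\mid n$ larger than $\frac1{10}\log n$. They form a
proportion $o(1)$, because $n$ has $o(\log n)$ prime factors. Finally, the
valuations of $\gamma_i(x)$ at the primes $\ell\leq K$ are bounded outside
a proportion as small as we like. As $g_i(x)$ divides $k(C_i)\gamma_i(x)$,
this proves \eqref{eq:div}.

The pair $(x,y)$ is primitive at each $\ell\mid N_1$, being congruent to
$(\hat x,\hat y)$. It is primitive at $p$ if $p\nmid n$. If $p\mid n$ and
$x$ is good, it is primitive at $p$ too, since $x$ is then a nonzero
multiple of $\tau$ modulo $p$. At any other prime, $\gamma(x)=0$ and
$\gamma(y)$ is a unit, so primitivity fails only if
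$\bar x\equiv0\pmod\ell$. The image of $\Lambda_0$ in
$\bar\Lambda/\ell\bar\Lambda$ has dimension $2r-2$. For fixed $\ell$, the
proportion of failures is thus at most $\ell^{-2}+o(1)$. It is also
$O(\ell^{-2})$ uniformly, since $\ell$ has to divide $\gamma_1(x)$ and
$\gamma_2(x)$. We conclude from $\sum_{\ell\geq3}\ell^{-2}<1/4$.
\end{proof}

\subsection{An orbit which nearly fills a box}

Choose nonzero integer multiples $\lambda_i'\in\Lambda_0$ of the
$\lambda_i$, such that $\lambda_m'$ lies in the lattice $\Lambda'$
generated by $\lambda_1',\dots,\lambda_{m-1}'$. Take $K>1/\varepsilon$ as
in lemma~\ref{lem:gcd}. By (2), we can take it so large that, for $\ell>K$,
any $m-1$ of the $\lambda_i'$ form a basis of $\Lambda'/\ell\Lambda'$, and
the $\gamma_i$ are pairwise independent on this space. Put
$v_i=Q_0\lambda_i'$ and $\Lambda_1=Q_0\Lambda'$. Note that $Q$ is prime to
$Q_0$, and that $Q=o(n)$ by Chebyshev's bound.

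\begin{lem}\label{lem:walk}
Let $\ell>K$, and consider a coset of $\Lambda_1$ in $\Lambda$, taken
modulo $\ell\Lambda_1$. Define the $i$th random step from a point $\xi$ as
follows: add a uniformly chosen multiple of $v_i$ if
$\gamma_i(\xi)\not\equiv0\pmod\ell$, and do not move otherwise. Start from
a uniform point, and perform the steps $1,\dots,m$ twice. Then the joint
law of the initial and final points is within $O_d(\ell^{-2})$ of the
uniform law, in total variation.
\end{lem}

\begin{proof}
Each step preserves the uniform law $U$, because $\gamma_i(v_i)=0$. Let $P$
be the transition matrix of one round. Call $\xi$ singular if two of the
$\gamma_i(\xi)$ vanish. The singular set $Z_0$ has density
$O_d(\ell^{-2})$.

Start from a nonsingular $\xi$. Compare the round with the process which
adds independent uniform multiples $s_iv_i$, skipping step $i$ only when
the current value of $\gamma_i$ is identically zero as an affine function
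of the earlier $s_j$. At most one step is skipped, so this process ends at
a uniform point. It agrees with the round with probability at least
$1-m/\ell$. Hence $\|P(\xi,\cdot)-U\|_1\leq2m/\ell$.

For any $\xi$, the identity
\[
P^2(\xi,\cdot)-U=\sum_{\xi'}\bigl(P(\xi,\xi')-U(\xi')\bigr)
\bigl(P(\xi',\cdot)-U\bigr)
\]
now gives
\[
\|P^2(\xi,\cdot)-U\|_1\leq\frac{2m}\ell\|P(\xi,\cdot)-U\|_1
+2P(\xi,Z_0)+2U(Z_0).
\]
The average of the right-hand side over $\xi$ is $O_d(\ell^{-2})$.
\end{proof}

By a \emph{box} we mean the trace of a coset of $\Lambda_1$ on the dilate
by $n$ of a fixed parallelepiped with edges parallel to
$v_1,\dots,v_{m-1}$.

\begin{lem}\label{lem:box}
There is a box $Z\subset\X$ such that the surfaces $S(x,y)$ are primitive
and equivalent to one another for a proportion $1-O(\varepsilon)$ of the
$x\in Z$.
\end{lem}

\begin{proof}
Call $x$ regular if it is good and satisfies \eqref{eq:div}. Irregular
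points form a proportion at most $2\varepsilon$ of $\X$. Cover all but a
proportion $\varepsilon$ of $\X$ by a bounded number of disjoint boxes. The
boxes in which irregular points have density above $10\varepsilon$ cover at
most one fifth of $\X$. By lemma~\ref{lem:gcd}, one of the other boxes, say
$Z$, has at least a quarter of its points primitive.

Choose at random two points of $Z$ which are congruent modulo $Q\Lambda_1$.
Join them by changing one coordinate at a time in the basis
$v_1,\dots,v_{m-1}$. Since $Q=o(n)$, each point of this path is
asymptotically uniform in $Z$. With probability $1-O(\varepsilon)$ they are
all regular, and then \eqref{eq:move} shows that the two surfaces are
equivalent. So there is a function $F$, from $Z$ modulo $Q\Lambda_1$ to
equivalence classes, such that $S(x,y)\in F(x)$ outside a proportion
$O(\varepsilon)$ of $Z$.

Next, take $x$ uniform in $Z$, and let $x'=x+sv_i$, with $s$ uniform among
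the multiples of $\gcd(\gamma_i(x),Q)$ in $[0,Q)$. The point $x'$ is
asymptotically uniform in $Z$. By \eqref{eq:move}, $F(x)=F(x')$ with
probability $1-O(\varepsilon)$. Modulo $Q\Lambda_1$, this move is the
product over $\ell\mid Q$ of independent $i$th steps. After two rounds of
such moves, $F$ has kept its value with probability $1-O(\varepsilon)$. By
lemma~\ref{lem:walk}, the initial and final points are independent and
uniform, up to an error $O_d(\sum_{\ell>K}\ell^{-2})=O(\varepsilon)$. So
$F$ is constant outside a proportion $O(\varepsilon)$. Its value is a class
of primitive surfaces, because a quarter of $Z$ is primitive.
\end{proof}

\subsection{Conclusion}

The primitive surfaces of lemma~\ref{lem:box} have type $\ty$, since their
periods are congruent to $(\hat x,\hat y)$ modulo $N_0$. Let $B_n$ be the
set of points of $\E_n^\ty$ equivalent to them, and $\beta_n$ its density.

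The surface $S(x+sy,y)$ is equivalent to $S(x,y)$ for integer $s$. For a
small fixed $\rho>0$, consider the points $x+sy$ with $x\in Z$ and
$0\leq s\leq\rho n$. They form the trace of a coset of $\Lambda_1+\Z y$ on
$n\Pi$, where $\Pi$ is a fixed parallelepiped of full dimension in the
hyperplane $\pr xy=1$. A proportion $1-O(\varepsilon)$ of them give points
of $B_n$. Choose a multiple $N$ of $N_0$ such that
$N\Lambda\cap y^\perp\subset\Lambda_1+\Z y$. Subdivide $\Pi$, and split the
coset into classes modulo $N$. We find a fixed class $\xi$ and a fixed
parallelepiped $\Pi'$, as small as we like, such that the same proportion
holds in the set
\[
\{x\in\Lambda\cap n\Pi'\colon x\equiv\xi\pmod N\},
\]
which has $\gg n^{d-1}$ elements.

Let $\zeta$ be the residue of $(\xi,y)$. Choose a continuous function
$\theta\geq0$ on $\M(N)$, supported in a thin neighbourhood of
$\Pi'\times\{y\}$, whose restriction to $\{\pr xy=1\}\times\{y\}$ is
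supported in $\Pi'$ and approximates its indicator function. Imaginary
periods of square-tiled surfaces are integers. So the points $z$ with $n$
squares, residue $\zeta$ and $\theta(\hat z)\neq0$ all come from the set
above. Hence
\[
\sum_{z\in\E_n(\zeta),\ z\text{ above }B_n}\theta(\hat z)\geq
(1-O(\varepsilon))\sum_{z\in\E_n(\zeta)}\theta(\hat z),
\]
and both sides are $\gg n^{d-1}$. Proposition~\ref{prop:indep} yields
$\beta_n\geq1-O(\varepsilon)$ for large $n$. This proves
theorem~\ref{thm:main}.

\begin{proof}[Proof of corollary~\ref{cor:fields}]
The Euler product in theorem~\ref{thm:main} is at least $6/\pi^2$. So there
is $\kappa>0$ such that, for large $n$, the $O_n^\ty$ are exactly the
orbits of primitive surfaces of $\M$ with $n$ squares which have at least
$\kappa n^{d-1}$ elements. The variety $\M$ is defined over a number field
\cite{Fi}. The absolute Galois group of this field permutes the
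Teichm\"uller curves of $\M$ generated by primitive surfaces with $n$
squares, since these are components of a Hurwitz space defined over $\Q$.
It preserves the size of the orbit, which is the number of covers of a
generic elliptic curve in the component. Hence it permutes the curves of
the $O_n^\ty$, and their number is bounded.
\end{proof}

\end{document}
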